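# The mean square of ζ and of Dirichlet L-functions in almost all short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting behaviour of $\int|\zeta(\frac12+it)|^2dt$ over a random interval of length $H$ at height $T$, for all $(\log T)^{-1+\varepsilon}\le H\le T$. When $H\to\infty$ the integral is almost always asymptotic to $H\log T\cdot\operatorname{erf}\big(\log H/(2\sqrt{\log\log T})\big)$. When $H$ is fixed or tends to zero, the limit is a critical multiplicative chaos. Corresponding results hold for Dirichlet $L$-functions of prime modulus. All results are unconditional.

## 1. Introduction

We treat two families together.

- **(A)** $Q=T$, $\tau$ is uniform on $[T,2T]$, $\chi(k)=k^{-i\tau}$, and $\mathcal L(h)=\zeta(\frac12+i\tau+ih)$.
- **(B)** $Q=q$ is prime, $\chi$ is a uniformly chosen non-principal character mod $q$, and $\mathcal L(h)=L(\frac12+ih,\chi)$.

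Put $n=\log\log Q$ and $\operatorname{erf}(x)=\frac2{\sqrt\pi}\int_0^xe^{-u^2}du$. Let $X$ be the Steinhaus random completely multiplicative function, which we call *the model*. We write $O_P$ and $o_P$ for bounds in probability.

### Previous results

Saksman and Webb [SW, Theorem 1.9] proved that the critically normalised Steinhaus Euler product converges in law to a critical Gaussian multiplicative chaos, weighted by a positive continuous random function. They conjectured the same limit for $|\zeta|^2$, up to a constant [SW, Conjecture 1.11]. Atherfold [At, Conjecture 1] made the analogous conjecture for (B).

Arguin, Ouimet and Radziwiłł [AOR] found the typical size of the mean square of $\zeta$ over intervals of length a power of $\log T$, up to a factor $(\log T)^{o(1)}$. Harper [Ha, Theorem 1] for (A), and Atherfold [At, Theorem 1] for (B), proved that uniformly in $0\le r\le1$,
$$\mathbb E\Big(\int_{-1/2}^{1/2}|\mathcal L(h)|^2dh\Big)^r\ll\Big(\frac{\log Q}{1+(1-r)\sqrt n}\Big)^r.\tag{1}$$
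Both left the matching lower bound open. On shrinking intervals, upper tail bounds are due to Arguin and Hamdan [AH] and to Atherfold [At]. For *random* Euler products, Harper, Soundararajan and Xu [HSX] proved concentration on long intervals, with the error function that appears below.

### Results

**Theorem 1 (growing intervals).** *Let $H=H(Q)\to\infty$, with $H\le T$ in (A) and $H\le\sqrt{\log q}$ in (B). Then*
$$\int_{-H/2}^{H/2}|\mathcal L(h)|^2dh=(1+o_P(1))\,H\log Q\cdot\operatorname{erf}\Big(\frac{\log H}{2\sqrt{\log\log Q}}\Big).$$

So the Hardy–Littlewood asymptotic $H\log T$ holds in almost all such intervals exactly when $\log H/\sqrt{\log\log T}\to\infty$.

In the next two theorems, measures are restricted to an arbitrary fixed compact interval $I_0$ of positive length, and carry the weak topology.

**Theorem 2 (fixed intervals).** *The limit*
$$\lambda=\lim_{k\to\infty}\sqrt k\prod_{p\le\exp(e^k)}\frac{1-1/p}{|1-X(p)p^{-1/2-ih}|^2}\,dh$$
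*exists in probability and is almost surely nonzero. In both families,*
$$\frac{\sqrt{\log\log Q}}{\log Q}\,|\mathcal L(h)|^2dh\longrightarrow\lambda\quad\text{in law}.$$

Let $\beta$ be a complex Brownian motion with $\mathbb E|\beta_u|^2=u$, and put
$$\mathcal G_0(h)=\Re\int_0^1\frac{e^{-ihu}-1}{\sqrt u}\,d\beta_u,\qquad \mathcal G_k(h)=\Re\int_1^{e^k}\frac{e^{-ihu}}{\sqrt u}\,d\beta_u\quad(k\ge1).$$

**Theorem 3 (shrinking intervals).** *The critical chaos $\tilde\lambda=\lim_k\sqrt k\,e^{2\mathcal G_k(h)-k}dh$ exists in probability and is almost surely nonzero. Fix $0<\theta<1$, and let $\delta=\delta(Q)\to0$ with $\delta\ge(\log Q)^{-\theta}$. In both families,*
$$\frac{e^\gamma\sqrt{\log(\delta\log Q)}}{\delta\log Q}\prod_{p\le e^{1/\delta}}\Big|1-\frac{\chi(p)}{\sqrt p}\Big|^2\,|\mathcal L(\delta h)|^2dh\longrightarrow e^{2\mathcal G_0}\tilde\lambda\quad\text{in law},$$
*where $\gamma$ is Euler's constant.*

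**Corollary 4.** *(a) For fixed $0<r<1$, in both families, the left side of (1) is asymptotic to $\mathbb E[\lambda([-\frac12,\frac12])^r]\,(\log Q/\sqrt n)^r$.*

*(b) For $\zeta$, the two sides of (1) have the same order, uniformly in $0\le r\le1$.*

**What is new.** Theorem 2 proves the critical Saksman–Webb conjecture, with constant 1, and Atherfold's conjecture. Atherfold reports that the former will be settled in forthcoming work of Harper, Saksman and Webb. I have not seen that work, and I claim no priority for case (A) of Theorem 2 or of Corollary 4(a).

To my knowledge, Theorem 1, the limit law in Theorem 3, Corollary 4(b) and all the results for (B) are new. The existence of the chaos measures is not new, but it follows from our argument. The subcritical conjecture [SW, Conjecture 1.10] is not addressed.

**Method.** We use the idea of Arguin and Creighton [AC], which descends from [ABR]. One confines the partial sums of $\log L$ to a corridor and encodes the corridor by short Dirichlet polynomials. A twisted mollified moment then shows that the rest of $L$ is nearly independent of the corridor. They obtain an upper bound for a tail probability at one point. We need an asymptotic version at two points, and we run a recursion down to a bounded number of primes.

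The smooth–rough factorisation and the Taylor expansion follow Harper [Ha]. Pairs of barriers are also used in [HSX]. Conditioning at an intermediate scale is a standard approach to Seneta–Heyde norming [BM]. For related work on the model, see [GW].

## 2. Notation and standard estimates

There are two settings:

- *macroscopic*: $\delta=1$, $y_0=1$, $\theta=0$;
- *mesoscopic*: $\delta$ is as in Theorem 3 and $y_0=e^{1/\delta}$.

Implied constants may depend on $\theta$. Put $s=\frac12+i\delta h$, $y_j=\exp(e^j/\delta)$ for $j\ge1$, and
$$J_*=\lfloor\log(\delta\log Q)-20\log n\rfloor,\quad y=y_{J_*},\quad\sigma=\frac{\log Q}{n^2},\quad N=\sqrt Q\,e^{-\sigma}.$$
Thus $n\ll J_*\le n$ and $e^{-1}\le n^{20}\log y/\log Q\le1$. Define
$$Y_p(h)=-\log|1-\chi(p)p^{-s}|,\qquad S_j=\sum_{y_0<p\le y_j}Y_p,\qquad v_j=-\sum_{y_0<p\le y_j}\log(1-1/p),$$
$$W_j=S_j-v_j,\qquad M_j=e^{2S_j-v_j}=e^{2W_j+v_j}.$$
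By Mertens' theorem $v_j=j+O(1)$ and $v_j-v_{j-1}\asymp1$.

An integer is *$z$-smooth* if all its prime factors are at most $z$, and *$z$-rough* if they all exceed $z$. The large primes are represented by
$$R(h)=\sum_{\substack{k\le N\\ k\ y\text{-rough}}}\frac{\chi(k)}{k^s},\qquad\rho(x)=\sum_{\substack{k\le x\\ k\ y\text{-rough}}}\frac1k,\qquad\rho=\rho(N)\ll n^{20},\qquad\mathcal R=\frac{|R|^2}\rho.$$
We write $\mathbb E_X$ and $\mathbb P_X$ when $\chi$ is replaced by $X$.

**Mean values.** For $x<Q$,
$$\mathbb E\sum_{k\le x}a_k\chi(k)\overline{\sum_{k\le x}b_k\chi(k)}=\sum_{k\le x}a_k\overline{b_k}+O\Big(\frac xQ\|a\|_2\|b\|_2\Big).\tag{2}$$
This is the Montgomery–Vaughan theorem in (A) and orthogonality in (B). Sections 3–5 use no other arithmetic property of $\chi$, so they also apply to $\chi=X$, with $Q$ arbitrarily large.

A *short form* is a linear combination of the $\chi(p^r)$ and $\overline{\chi(p^r)}$ with $p\le y$ and $p^r\le y^4$, whose coefficients have total absolute value at most $y$. Deleting the prime powers above $y^4$ from $S_j$ changes it by $O(1/y)$ and leaves a short form $S_j^\flat$. Its derivative in $h$ is also a short form.

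If $\Pi$ is a product of at most $n^{15}$ short forms and $P$ is a Dirichlet polynomial of length at most $N^2$, then
$$\mathbb E\,\Pi|P|^2=\mathbb E_X\Pi|P|^2+O(e^{-\sigma}\mathbb E_X|P|^2).\tag{3}$$
To see this, expand $\Pi$ into terms $\chi(k)\overline{\chi(k')}$ and apply (2) to $\chi(k)P$ and $\chi(k')P$. The total error factor is at most $y^{5n^{15}}N^2/Q\le e^{-\sigma}$.

**Estimates in the model.** For real $b$ we have $(b+j)^2\le(b^2+j)(1+j)$ for all $j\ge0$. Hence
$$\mathbb E_Xe^{2bY_p}=\sum_{r\ge0}\binom{b+r-1}{r}^2p^{-r}\le(1-1/p)^{-b^2},\tag{4}$$
with equality at $b=1$. In particular $\mathbb E_XM_j=1$ and $\mathbb E_XM_je^{tW_j}\le e^{t^2v_j/4}$. It follows that
$$\mathbb E_XM_j^r\le e^{(r^2-r)v_j},\quad\mathbb P_X(|S_j|>x)\le2e^{-x^2/v_j},\quad\mathbb E_XS_j^{2k}\le2\,k!\,v_j^k,\quad\mathbb E_XM_j|W_j|\ll\sqrt j.\tag{5}$$
If $\Lambda$ is a sum of independent centred variables bounded by constants $c_p$, Hoeffding's inequality gives
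$$\|\Lambda\|_{2k}\ll\Big(k\sum c_p^2\Big)^{1/2}.\tag{6}$$
Expanding each Euler factor gives, for $0\le k\le j$,
$$\mathbb E_X\,\frac{M_j}{M_k}(h)\frac{M_j}{M_k}(h+u)=\exp\Big(2\sum_{y_k<p\le y_j}\frac{\cos(\delta u\log p)}p+O(1/y_k)\Big).\tag{7}$$
The prime number theorem and partial summation give, for $1<y_j\le x_1<x_2$,
$$\sum_{x_1<p\le x_2}p^{-1+i\delta u}\ll\frac1{|u|e^j}+(1+|u|)e^{-c\sqrt{\log y_j}}.\tag{8}$$
The last term is $O(e^{-J})$ if $j\ge3\log J$ and $|u|\le e^J$.

Finally, on an interval of length $H\ge1$ we have $\max g\le\int(g+|g'|)$ for $g\ge0$. So any random $C^1$ function $\Lambda$ on such an interval satisfies
$$\mathbb E\max|\Lambda|^{2k}\le H\sup_h\big(\|\Lambda\|_{2k}^{2k}+2k\|\Lambda\|_{2k}^{2k-1}\|\Lambda'\|_{2k}\big).\tag{9}$$

## 3. The corridor and the twisted moment

In Sections 3–5, $J\le J_*$ is a sufficiently large integer, and
$$\ell=(\log J)^2,\qquad1\le H\le e^J,\qquad a=\tfrac12\log H,\qquad\mathcal H=[-H/2,H/2].$$
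The integer $m$ satisfies $\ell\le m\le J/2$. The function $K$ is either $1$ or $\mathcal R$, the second choice being allowed only when $J=J_*$. Every fixed power of $J$ is $e^{o(\ell)}$.

**Lemma 5.** *The event*
$$\mathcal E=\{|S_j(h)|\le v_j+a+\ell\ \text{ for all }1\le j\le J,\ h\in\mathcal H\}$$
*has probability $1-O(e^{-\ell})$.*

*Proof.* Fix $j$, and put $x=v_j+a+\ell-1$ and $k=\lfloor x^2/v_j\rfloor$. Then $v_j+2a+2\ell-3\le k\ll J^2$. By (3), (5) and (6),
$$\mathbb E(S_j^\flat)^{2k}\ll k!\,v_j^k,\qquad\|(S_j^\flat)'\|_{2k}\ll\sqrt k\,e^j.$$
By (9) and Markov's inequality,
$$\mathbb P\big(\max_{\mathcal H}|S_j^\flat|>x\big)\ll Hk^{3/2}e^j\,k!\,(v_j/x^2)^k\ll Hk^2e^{j-k}\ll J^4e^{-2\ell}.$$
Now sum over $j$. ∎

Let $\psi$ be the probability density proportional to $\exp(-1/(x(1-x)))$ on $(0,1)$. Put
$$b^+=a+\ell,\qquad b^-=a-4\ell,\qquad\phi^\pm=\mathbf 1_{[-4J-1,\,b^\pm]}*\psi.$$
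Then $0\le\phi^-\le\phi^+\le1$. Also $\phi^\pm=1$ on $[-4J,b^\pm]$, and $\phi^\pm=0$ outside $[-4J-1,b^\pm+1]$. Define functions of $h$ by
$$B=M_m\prod_{1\le j\le m}\phi^+(W_j),\qquad G^\pm=B\,\frac{M_J}{M_m}\prod_{m<j\le J}\phi^\pm(W_j).$$
On $\mathcal E$ we have $-3J\le W_j\le b^+$, so $B=M_m$ and $G^+=M_J$ throughout $\mathcal H$.

For $\ell\le m_1<m_2\le J$, let $\Delta=(W_j-W_{m_1})_{m_1<j\le m_2}$ and
$$g^\pm_w(x)=e^{2x_{m_2}+v_{m_2}-v_{m_1}}\prod_{m_1<j\le m_2}\phi^\pm(w+x_j),\qquad\Psi^\pm_{m_1,m_2}(w)=\mathbb E_X\,g^\pm_w(\Delta(h)).$$
The last quantity lies in $[0,1]$ and does not depend on $h$. Put $U^\pm=B\,\Psi^\pm_{m,J}(W_m)$. In the model, $U^\pm$ is the conditional expectation of $G^\pm K$ given $(X(p))_{p\le y_m}$.

**Lemma 6.** *We have $\mathbb E_XK(h)K(h+u)\ll J^{40}$. If $e^{4\ell-m}\le|u|\le e^J$, this expectation is $1+O(J^{40}e^{-4\ell})$.*

*Proof.* We may assume $K=\mathcal R$. Extracting common factors gives
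$$|R(h)|^2=\sum_{(b,c)=1}\frac{X(b)\overline{X(c)}}{\sqrt{bc}}\,(b/c)^{-i\delta h}\rho\Big(\frac N{\max(b,c)}\Big),$$
where $b,c\le N$ are $y$-rough. The variables $X(b)\overline{X(c)}$ are orthonormal, so
$$\mathbb E_X\mathcal R(h)\mathcal R(h+u)=\sum_{(b,c)=1}\frac{(b/c)^{i\delta u}}{bc}\cdot\frac{\rho(N/\max(b,c))^2}{\rho^2}.$$
This is at most $\rho^2\ll J^{40}$. The term $b=c=1$ equals 1.

In every other term, let $p$ be the largest prime factor of $bc$. By symmetry suppose $b=pb'$. For fixed coprime $b'$ and $c$, the prime $p$ runs over all primes in an interval lying above $y$. The last factor of the summand is monotone in $p$ and lies in $[0,1]$. By (8) and partial summation, the sum over $p$ is $O(e^{-4\ell}/(b'c))$. Summing over $b'$ and $c$ costs a factor $\rho^2$. ∎

**Lemma 7 (twisted moment at two points).** *Let $G_1,G_2\in\{1,B,G^\pm,U^\pm\}$ and $K_1,K_2\in\{1,K\}$. Uniformly in $h$ and $h'$,*
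$$\mathbb E\,(G_1K_1)(h)\,(G_2K_2)(h')=\mathbb E_X\,(G_1K_1)(h)\,(G_2K_2)(h')+O(e^{-J}).$$

*Proof.* Write $W=(W_1,\dots,W_J)$. We first show that each of $1,B,G^\pm,U^\pm$ has the form
$$\int_{\mathbb R^J}e^{i\xi\cdot W}d\nu(\xi),\qquad\text{with}\quad\int e^{c\sqrt{\|\xi\|_1}}\,d|\nu|(\xi)\le e^{J^2}.\tag{10}$$

The standard bound $\|\psi^{(r)}\|_\infty\le C^{r+1}r!^2$ shows that the Fourier transforms of $\psi$ and $e^{2x}\psi$ are $O(e^{-2c\sqrt{|\xi|}})$. Hence the transforms of $\phi^\pm$ and $e^{2x}\phi^\pm$ obey the same bound with extra factors $J$ and $e^{2J}$ respectively. Taking products, and using $\sqrt{\|\xi\|_1}\le\sum\sqrt{|\xi_j|}$, gives (10) for $B$ and $G^\pm$. For the function 1 it is trivial.

To obtain $U^\pm$ from $G^\pm$, replace $W_j$ by $W_m+\Delta_j$ for $j>m$ and average over $\Delta$ in the model. This multiplies $\nu$ by a characteristic function and pushes it forward by a map that does not increase $\|\xi\|_1$. So (10) persists.

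Write $K_1(h)K_2(h')=|P|^2$. Here $P$ has length at most $N^2$ and is supported on $y$-rough integers. By Lemma 6 and (2), its mean square is $O(J^{40})$ under both laws.

Insert (10) for $G_1$ and $G_2$. Frequencies with $\|\xi\|_1+\|\xi'\|_1>J^6$ contribute $O(J^{40}e^{2J^2-cJ^3})$. For the other frequencies, the random part of the phase is $A+O(J^6/y)$, where
$$A=\xi\cdot S^\flat(h)+\xi'\cdot S^\flat(h')$$
is a real short form. Take $r=2J^{14}$, and use
$$\Big|e^{iA}-\sum_{k<r}\frac{(iA)^k}{k!}\Big|\le\frac{A^r}{r!}.$$
In the model $A$ and $P$ are independent, so (6) gives
$$\frac{\mathbb E_XA^r|P|^2}{r!}\ll J^{40}\big(CJ^6\sqrt{J/r}\big)^r\ll e^{-r}.$$
Apply (3) to each $A^k|P|^2$ with $k\le r$. This gives
$$\mathbb E\,e^{iA}|P|^2-\mathbb E_Xe^{iA}|P|^2\ll e^{-r}+J^{40}e^{-\sigma}\ll e^{-J^3}.$$
The error $O(J^6/y)$ in the phase also contributes $O(e^{-J^3})$. Integrating over $\xi$ and $\xi'$ costs at most $e^{2J^2}$. ∎

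## 4. Barrier estimates in the model

**Lemma 8.** *Let $\ell\le m_1<m_2\le J$ and $w,w'\in[-4J-1,J]$. Fix a sign, and abbreviate $g_w=g_w^\pm$ and $\Psi=\Psi^\pm_{m_1,m_2}$.*

*(a) If $w\ge-3J$, then*
$$\Psi(w)=\operatorname{erf}\Big(\frac{(a-w)_+}{\sqrt{v_{m_2}-v_{m_1}}}\Big)+O\Big(\frac\ell{\sqrt{m_2-m_1}}\Big).$$
*The upper bound holds without the condition $w\ge-3J$.*

*(b) If $e^{4\ell-m_1}\le|u|\le e^J$, then*
$$\mathbb E_X\,g_w(\Delta(h))\,g_{w'}(\Delta(h+u))=\Psi(w)\Psi(w')+O(J^2e^{-4\ell}).$$

*Proof.* One prime at a time, replace $(Y_p(h),Y_p(h+u))$ by a centred Gaussian pair with variances $-\frac12\log(1-1/p)$ and correlation $\cos(\delta u\log p)$. The means agree, the covariances agree up to $O(p^{-2})$, and the third absolute moments are $O(p^{-3/2})$. All derivatives of $g_w$ and $g_{w'}$ of order at most three are bounded by $e^{O(J)}$. By Taylor's theorem the total error is at most $e^{O(J)}y_{m_1}^{-1/2}\ll e^{-J}$, because $\log y_{m_1}\ge e^\ell$.

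After the replacement, $\Delta_j(h)$ becomes $\Gamma_j=\mathsf b(t_j)-2t_j$. Here $\mathsf b$ is a standard Brownian motion and $t_j=(v_j-v_{m_1})/2$. Put $t=t_{m_2}$. The exponential factor in $g_w$ is now $e^{2\mathsf b(t)-2t}$, so the Cameron–Martin formula gives
$$\Psi(w)=\mathbb E\prod_j\phi^\pm(w+\mathsf b(t_j))+O(e^{-J}).$$

For $w\ge-3J$, the expectation on the right is at least
$$\mathbb P\big(\max_{[0,t]}\mathsf b\le b^\pm-w\big)-\mathbb P\big(\min_{[0,t]}\mathsf b<-J\big),$$
and the second probability is $O(e^{-J/2})$. For every $w$, the expectation is at most
$$\mathbb P\big(\max_{[0,t]}\mathsf b\le b^\pm+1+\ell-w\big)+O(Je^{-c\ell^2}).$$
The error here bounds the probability that $\mathsf b$ oscillates by more than $\ell$ on some $[t_{j-1},t_j]$. Since $\mathbb P(\max_{[0,t]}\mathsf b\le x)=\operatorname{erf}(x_+/\sqrt{2t})$, part (a) follows.

For (b), let $\Gamma'$ be the Gaussian vector that replaces $\Delta(h+u)$. By (8), $c_{jk}:=\operatorname{Cov}(\Gamma_j,\Gamma'_k)\ll e^{-4\ell}$. For $z\in[0,1]$, let $\mathbb E_z$ refer to the Gaussian law with the same marginals and with cross-covariances $zc_{jk}$. Gaussian integration by parts gives
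$$\frac d{dz}\mathbb E_z\,g_w(\Gamma)g_{w'}(\Gamma')=\sum_{j,k}c_{jk}\,\mathbb E_z\,\partial_jg_w(\Gamma)\,\partial_kg_{w'}(\Gamma').$$
We have $\partial_jg_w(x)\ll e^{2x_{m_2}+2t}$. So each expectation on the right is $\ll\exp(4zc_{m_2m_2})\ll1$. Integrating over $z$ proves (b). ∎

We record a ballot estimate:
$$\mathbb E_XB\ll\eta:=\min\Big(1,\frac{a+\ell}{\sqrt m}\Big).\tag{11}$$
Indeed $\mathbb E_XB\le\mathbb E_XM_m=1$, which suffices if $m\le\ell^2$. Otherwise condition at $m_1=\lceil\ell\rceil$ and apply Lemma 8(a) with $m_2=m$. This gives
$$\mathbb E_XB\ll m^{-1/2}\,\mathbb E_XM_{m_1}(a+\ell+|W_{m_1}|),$$
and (5) completes the proof of (11).

## 5. The recursion

**Proposition 9.** *For every interval $I\subset\mathcal H$,*
$$\mathbb E\,\mathbf 1_{\mathcal E}\left|\frac1H\int_I\Big(M_JK-M_m\operatorname{erf}\Big(\frac{(a-W_m)_+}{\sqrt{v_J-v_m}}\Big)\Big)dh\right|\ll\frac{\ell\eta}{\sqrt J}.$$

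*Proof.* On $\mathcal E$ we have $M_JK=G^+K$. We replace this first by $G^-K$, then by $U^-$, and finally by the stated main term.

*Step 1: lowering the barrier.* We have $G^+\ge G^-$. By Lemma 7, Lemma 8(a) and (11),
$$\mathbb E(G^+-G^-)K=\mathbb E_XB\cdot(\Psi^+_{m,J}-\Psi^-_{m,J})(W_m)+O(e^{-J})\ll\frac{\ell\eta}{\sqrt J}.$$
The range $W_m<-3J$ is negligible, since $B\le e^{-6J+v_m}$ there.

*Step 2: the variance.* We claim that
$$\mathbb E\Big(\frac1H\int_I(G^-K-U^-)\,dh\Big)^2\ll e^{-\ell}.\tag{12}$$
Expanding the square and using Lemma 7, we may work in the model. There $U^-$ is a conditional expectation of $G^-K$, so the left side equals
$$\frac1{H^2}\iint_{I^2}\mathbb E_X\big[(G^-K)(h)(G^-K)(h')-U^-(h)U^-(h')\big]\,dh\,dh'.\tag{13}$$
Put $u=h'-h$.

First suppose $|u|<e^{4\ell-m}$, and discard the subtracted term. Let $k$ be the least integer in $(m,J]$ with $|u|\ge e^{-k}$, or $k=J$ if there is none. The barrier at scale $k$ and at the point $h'$ gives
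$$G^-(h)G^-(h')\ll e^{2b^-+k}\,M_k(h)\,\frac{M_J}{M_k}(h)\frac{M_J}{M_k}(h').\tag{14}$$
By independence, (7) and (8), the expectation of this is
$$\ll e^{2b^-+k}\ll He^{-8\ell}\big(e^m+\min(e^J,|u|^{-1})\big).$$
The factor $K(h)K(h')$ is independent of (14) and has expectation $O(J^{40})$. Hence these pairs contribute at most $O\big(J^{40}e^{-8\ell}(e^{4\ell}+J)\big)=O(e^{-\ell})$ to (13).

Now suppose $|u|\ge e^{4\ell-m}$. Condition on the primes up to $y_m$. By Lemmas 6 and 8(b), the integrand of (13) is
$$\ll J^{40}e^{-4\ell}\,\mathbb E_XB(h)B(h').$$
For $|u|\le1$, the argument of (14), with $b^+$ and with $k\in[1,m]$, gives
$$\mathbb E_XB(h)B(h')\ll He^{2\ell}\min(e^m,|u|^{-1}).$$
For $1\le|u|\le e^J$, use $B\le M_m$ and (7). Bound the primes up to $y_{\lceil3\log J\rceil}$ trivially and the others by (8). This gives $\mathbb E_XB(h)B(h')\ll J^6$.

So the pairs with $|u|\ge e^{4\ell-m}$ contribute $\ll J^{40}e^{-4\ell}(Je^{2\ell}+J^6)\ll e^{-\ell}$. This proves (12). The resulting error is acceptable, since $e^{-\ell/2}\ll1/J\le\ell\eta/\sqrt J$.

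*Step 3: the main term.* On $\mathcal E$, Lemma 8(a) shows that $U^-$ differs from the stated main term by $O(B\ell/\sqrt J)$. By Lemma 7 and (11), $\mathbb EB\ll\eta$. ∎

Write $\langle Y\rangle=\mathbb E\min(1,|Y|)$. This is subadditive and metrises convergence in probability.

**Corollary 10 (descent).** *Let $k$ be large, $k\le J\le J_*$ and $a\le k^{1/40}$. For every interval $I\subset\mathcal H$,*
$$\Big\langle\frac{\sqrt J}H\int_IM_JK\,dh-\frac{\sqrt k}H\int_IM_k\,dh\Big\rangle\ll k^{-1/16}.$$

*Proof.* First let $J\le k^2$, and take $m=\lfloor k^{1/4}\rfloor$. On $\mathcal E$ we have $x:=(a-W_m)_+\ll m$, so
$$\sqrt J\operatorname{erf}\Big(\frac x{\sqrt{v_J-v_m}}\Big)=\frac{2x}{\sqrt\pi}+O\Big(\frac{m^3}J\Big).$$
Also $\mathbb E\mathbf 1_{\mathcal E}M_m\le\mathbb EB\ll1$. Proposition 9 and Lemma 5 now give
$$\Big\langle\frac{\sqrt J}H\int_IM_JK-\frac2{\sqrt\pi H}\int_I(a-W_m)_+M_m\Big\rangle\ll e^{-\ell}+\frac{\ell(a+\ell)}{\sqrt m}+\frac1m\ll k^{-1/16}.$$
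The second integral does not depend on $J$ or $K$. Comparing with the case $J=k$, $K=1$ proves the claim for $J\le k^2$. For general $J$, iterate along $k,k^2,k^4,\dots$ and sum the errors. ∎

**Corollary 11 (concentration).** *Suppose $J\to\infty$ and $a/\ell\to\infty$. In the mesoscopic setting suppose also that $H\le1/\delta$. Then*
$$\frac1H\int_{\mathcal H}M_JK\,dh=(1+o_P(1))\operatorname{erf}(a/\sqrt J).$$

*Proof.* Take $m=\lceil\ell\rceil$ in Proposition 9, and note that $\ell/\sqrt J=o(\operatorname{erf}(a/\sqrt J))$. The error function in that proposition equals
$$\operatorname{erf}(a/\sqrt J)+O\big((|W_m|+\ell)/\sqrt J\big).$$
On $\mathcal E$ we have $2W_m=\log B-v_m$, so $M_m|W_m|\ll1+mB+e^{-2m}B^2$. By Lemma 7 and (5), the right side has expectation $O(\ell)$.

It remains to show that $H^{-1}\int_{\mathcal H}B\to1$ in mean square. By Lemma 7 we may do this in the model. If $B\ne M_m$, then $|S_j|>a$ for some $j\le m$. Since $a/m\to\infty$, (5) gives
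$$\|B-M_m\|_2\le e^{3v_m}\big(2me^{-a^2/v_m}\big)^{1/4}\to0.$$
So it suffices to show that the variance of $H^{-1}\int_{\mathcal H}M_m$ tends to zero.

In the macroscopic setting, expanding as in Lemma 6 shows that this variance is
$$\ll\sum_{b\ y_m\text{-smooth}}\ \sum_{c>b}\frac{\min\{1,(H\log(c/b))^{-2}\}}{bc}\ll\frac{e^m}H.$$
Here the summand decreases in $c$, so the inner sum is at most the corresponding integral.

In the mesoscopic setting, (7) and (8) give $\mathbb E_XM_m(0)M_m(u)=1+O(1/|u|)$ for $1\le|u|\le H$. By (5) this expectation is always $O(e^{2m})$. The variance is therefore $O((e^{2m}+\log H)/H)$. Both bounds tend to zero. ∎

## 6. From the L-function to the Euler product

Define a mollifier and a normalisation by
$$\Theta(h)=\prod_{p\le y_0}\Big(1-\frac{\chi(p)}{p^s}\Big),\qquad\kappa=\log Q\prod_{p\le y_0}\Big(1-\frac1p\Big)\asymp\delta\log Q.$$
In the macroscopic setting $\Theta=1$ and $\kappa=\log Q$.

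In the mesoscopic setting, delete the prime powers above $y^4$ and apply (2). This shows that $\log\Theta$ has mean square $O(n)$, and that its first three derivatives have mean square $O(1)$. Hence, uniformly on any fixed compact interval,
$$\log\Theta=O_P(\sqrt n),\qquad(\log\Theta)'=O_P(1),\qquad(\log\Theta)''=O_P(1).\tag{15}$$

**Proposition 12.** *Let $1\le H\le e^{J_*}$, with $H$ fixed in the mesoscopic setting. For every interval $I\subset\mathcal H$,*
$$\frac1{\kappa H}\int_I|\mathcal L(\delta h)\Theta(h)|^2dh=\frac1H\int_IM_{J_*}\mathcal R\,dh+O_P(1/n).$$

*Proof. Step 1: the approximate functional equation.* Let $D_x(h)=\sum_{k\le x}\chi(k)k^{-1/2-ih}$. For $|h|\le\log Q$ and $Q^{2/5}\le x\le Q^{3/5}$,
$$\mathbb E\big|\mathcal L(h)-D_x(h)-\omega(h)\overline{D_{Q/x}(h)}\big|^2\ll n.\tag{16}$$
Here $\omega$ is the unimodular factor in the functional equation. By Stirling's formula, $\omega(h)=Q^{-ih}e^{i\vartheta(h)}$ with $\vartheta',\vartheta''\ll n$.

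In (A), the Hardy–Littlewood formula [Ti, Theorem 4.13] has error $o(1)$ when the second sum has length $(\tau+h)/(2\pi x)$. The additional terms in (16) have $T/(7x)<k\le T/x$. Integrating termwise, their mean square is
$$\ll1+\frac1T\sum_{k\ne k'\le T^{3/5}}\frac1{\sqrt{kk'}\,|\log(k/k')|}\ll1.$$

In (B), [IK, Theorem 5.3 and Proposition 5.4] give the formula with smooth weights that depend on $\chi$ only through its parity. For a sum of nominal length $x$, the weight is $1+O((k/x)^{1/6})$, and it is $\ll_A(1+k/(x\sqrt{1+|h|}))^{-A}$. For each parity, extend the average to all non-principal characters and apply (2), the terms $k\ge q$ being negligible. Sharpening the cutoffs then costs $O(\log(2+|h|))$ in mean square. This proves (16).

Now take $x=\sqrt Qe^{\sigma u}$, and average over $u$ with a fixed smooth even probability density supported in $[-1,1]$. We obtain
$$\mathbb E\big|\mathcal L(\delta h)-D(h)-\omega(\delta h)\overline{D(h)}\big|^2\ll n,\qquad D(h)=\sum_k\frac{\chi(k)}{k^s}V(\log k).\tag{17}$$
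Here $0\le V\le1$ and $V^{(r)}\ll_r\sigma^{-r}$. Also $V(\log k)=1$ for $k\le N$, and $V(\log k)=0$ for $k>Ne^{2\sigma}$.

*Step 2: factorisation in the model.* Let $F(h)=\prod_{y_0<p\le y}(1-\chi(p)p^{-s})^{-1}$. We show that
$$2\rho e^{v_{J_*}}=\kappa(1+O(n^{-2})),\qquad\mathbb E_X|D\Theta-FR|^2\ll\kappa/n^2.\tag{18}$$

Let $\mathcal B$ be the set of integers whose $y$-rough part is at most $N$. It contains every integer up to $N$. Rankin's trick with exponent $1/\log y$ gives
$$\sum_{k\in\mathcal B,\ k>Ne^\sigma}\frac1k\le\rho\sum_{\substack{b>e^\sigma\\ b\ y\text{-smooth}}}\frac1b\ll\rho\,e^{-\sigma/\log y}\log y\ll1.$$
Thus
$$\rho\prod_{p\le y}(1-1/p)^{-1}=\sum_{k\in\mathcal B}\frac1k=\tfrac12\log Q+O(\sigma),$$
which is the first claim of (18).

Let $D_0$ be the part of $D$ supported on $y_0$-rough integers. The product $FR$ is the sum of $\chi(k)k^{-s}$ over the $y_0$-rough $k\in\mathcal B$. By the upper bound sieve,
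$$\mathbb E_X|D_0-FR|^2\ll1+\sum_{\substack{N<k\le Ne^{2\sigma}\\ k\ y_0\text{-rough}}}\frac1k\ll\delta\sigma\asymp\kappa/n^2.$$

In the macroscopic setting $D\Theta=D_0$. In the mesoscopic setting, write $k=bc$ with $b$ $y_0$-smooth and $c$ $y_0$-rough. The coefficient of $\chi(k)k^{-s}$ in $D\Theta-D_0$ vanishes if $b=1$ or $c>Q$. Otherwise it equals
$$\sum_{d\mid b}\mu(d)V(\log k-\log d).$$
This is a finite difference of order $\nu(b)$, the number of distinct primes dividing $b$, with steps at most $1/\delta$. It is therefore $\ll_r2^{\nu(b)}(\delta\sigma)^{-r}$ whenever $r\le\nu(b)$.

We have $\delta\sigma\ge(\log Q)^{(1-\theta)/2}$. Take $r=\lceil5/(1-\theta)\rceil$. The terms with $\nu(b)\ge r$ contribute $\ll(\delta\sigma)^{-2r}(\log Q)^5\ll1$ to the mean square. Those with $1\le\nu(b)<r$ contribute $\ll(\delta\sigma)^{-2}n^r\kappa\ll1$. This proves (18).

*Step 3: returning to the family.* Let $\Lambda$ and $\Lambda_0$ be $\log F$ and $\log\Theta$ with the prime powers above $y^4$ deleted. Put
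$$P=\sum_{r\le10n^2}\frac{\Lambda^r}{r!},\qquad P_0=\sum_{r\le10n^2}\frac{\Lambda_0^r}{r!},\qquad A=PR.$$
The polynomials $P$ and $P_0$ have length at most $y^{40n^2}\le e^{\sigma/2}$. In the model, (4) and (6) give
$$\|P-F\|_4+\|P_0-\Theta\|_4\ll\frac{\log Q}y+\sum_{r>10n^2}\frac{(C\sqrt{rn})^r}{r!}\ll e^{-n^2}.$$
Also $\|D\|_4\ll\log Q$, and $\|R\|_4\le\rho$ by the proof of Lemma 6. So (18) and (2) give
$$\mathbb E|DP_0-A|^2\ll\kappa/n^2,\qquad\mathbb E|A|^2\ll\kappa,\qquad\mathbb E_X|A|^4\ll\kappa^4.\tag{19}$$

Apply (3), (6) and (9) with $k=\lceil n\rceil$. This gives $\mathbb E\max_{\mathcal H}|\Lambda|^{2k}\le e^{O(n)}n^{2k}$, and likewise for $\Lambda_0$. Hence, with probability $1-o(1)$, both are bounded by $n^2$ on $\mathcal H$. On that event
$$P=F\,(1+O(e^{-n^2})),\qquad P_0=\Theta\,(1+O(e^{-n^2})).\tag{20}$$

Combine (15), (17), (19) and (20), and recall that $\kappa\gg e^{(1-\theta)n}$. With $\tilde\omega(h)=\omega(\delta h)\Theta(h)/\overline{\Theta(h)}$, we get
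$$\frac1H\int_{\mathcal H}\big|\mathcal L(\delta h)\Theta-A-\tilde\omega\bar A\big|^2dh=O_P(\kappa/n^2).$$
By the Cauchy–Schwarz inequality, the left side in the proposition equals
$$\frac2{\kappa H}\int_I|A|^2dh+\frac2{\kappa H}\Re\int_I\overline{\tilde\omega}\,A^2dh+O_P(1/n).$$
By (18)–(20), the first term is $H^{-1}\int_IM_{J_*}\mathcal R+O_P(n^{-2})$.

*Step 4: the oscillating term.* Write $\overline{\tilde\omega(h)}=g(h)Q^{i\delta h}$. By (15) and the bounds on $\vartheta$, the functions $g,g',g''$ are $O_P(n^2)$ uniformly on $\mathcal H$.

Replace $\mathbf 1_I$ by a smooth $f$ supported in $I$, with $\int|\mathbf 1_I-f|\ll1/n$ and $f,f',f''\ll n^2$. By (19) this costs $O_P(1/n)$.

Write
$$Q^{i\delta h}A^2=\sum_kc_k\chi(k)(Q/k)^{i\delta h}.$$
Here $k\le Qe^{-\sigma}$, so every frequency is at least $\delta\sigma$. By (19), $\sum|c_k|^2\ll\kappa^4$. By (2), the termwise second primitive of this sum has mean square $\ll\kappa^4/(\delta\sigma)^4\ll n^8$. Two integrations by parts now show that the oscillating term is $O_P(n^8/\kappa)$, which is negligible. ∎

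## 7. Proofs of the theorems

**Proof of Theorem 1.** We use the macroscopic setting, where $J_*\sim n$. First let $H\le\sqrt{\log Q}$, so that $H\le e^{J_*}$. By Proposition 12 it suffices to prove
$$\frac1H\int_{\mathcal H}M_{J_*}\mathcal R=(1+o_P(1))\operatorname{erf}(a/\sqrt n).$$
If $a\ge J_*^{1/50}$, this is Corollary 11. Otherwise put $k=\lceil a^{40}\rceil\le J_*$. Corollary 10, followed by Corollary 11 at scale $k$, gives
$$\frac{\sqrt{J_*}}H\int_{\mathcal H}M_{J_*}\mathcal R=\frac{\sqrt k}H\int_{\mathcal H}M_k+o_P(1)=(1+o_P(1))\frac{2a}{\sqrt\pi}.\tag{21}$$
In this range $\sqrt{J_*}\operatorname{erf}(a/\sqrt n)\sim2a/\sqrt\pi$, as required.

Now let $\sqrt{\log T}<H\le T$ in (A). Divide $\mathcal H$ into equal pieces of length $H'\in[\frac12\sqrt{\log T},\sqrt{\log T}]$. The nonnegative variable
$$\frac1{H'\log T}\int_{-H'/2}^{H'/2}|\mathcal L(h)|^2dh$$
tends to 1 in probability, by the case already proved. Its mean tends to 1 by the Hardy–Littlewood theorem. Hence it tends to 1 in $L^1$. The same holds at heights $T/2$ and $2T$.

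The height of the centre of each piece is uniform on a subinterval of $[T/2,4T]$ of length $T$. The triangle inequality in $L^1$ therefore gives the result, the error function being $1+o(1)$ here. ∎

**Proof of Theorems 2 and 3.**

*Fixed scales.* Fix $k$. In the macroscopic setting, (2) and Weyl's criterion show that $(\chi(p))_{p\le y_k}$ converges in law to $(X(p))_{p\le y_k}$.

In the mesoscopic setting we have $v_k\to k$, and
$$\big(\log|\Theta(0)/\Theta|,\,S_1,\dots,S_k\big)\longrightarrow(\mathcal G_0,\mathcal G_1,\dots,\mathcal G_k)\tag{22}$$
in law, in the uniform topology on compact intervals. In the model, the summands over primes are independent, centred and uniformly $o(1)$. The covariances converge by Mertens' theorem, with the substitution $u=\delta\log p$. So the finite-dimensional laws converge by Lindeberg's theorem, and their moments converge by (6). Formula (3) transfers these moments to $\chi$. Tightness holds because the $h$-derivatives have bounded mean square. This proves (22).

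Let $\hat M_k$ denote the limiting field. It is the Steinhaus version of $M_k$ in the macroscopic setting and $e^{2\mathcal G_k-k}$ in the mesoscopic setting.

*The limit measures.* Let $d$ be the bounded-Lipschitz metric on finite measures on $I_0$. It is complete and induces the weak topology. If $I_0$ is partitioned into intervals $I_1,I_2,\dots$ of length at most $\varepsilon$, then
$$d(\mu,\mu')\le\sum_{j\ge1}|\mu(I_j)-\mu'(I_j)|+\varepsilon(\mu+\mu')(I_0).\tag{23}$$

Let $Q\to\infty$ in Corollary 10, with $k$, $J$, $H$ fixed and $K=1$. This shows that the corollary holds for $\hat M$. So for each interval $I$, the masses $\sqrt k\int_I\hat M_k$ are Cauchy in probability, and in particular tight. By (23), the measures $\sqrt k\hat M_k\,dh$ converge in probability. This constructs $\lambda$ and $\tilde\lambda$.

Corollary 11 also passes to $\hat M$, on choosing $Q$ large enough in terms of $J$ and $H$. As in (21), the limiting mass of $\mathcal H$ is $(1+o_P(1))H\log H/\sqrt\pi$ as $H\to\infty$. By stationarity and additivity, the mass of $I_0$ is therefore positive with positive probability.

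Removing finitely many scales multiplies the limit measure by a positive continuous function. So positivity is a tail event, and by Kolmogorov's zero–one law it has probability one.

*Convergence.* Put
$$\mu_Q=\frac{\sqrt{J_*}}\kappa|\mathcal L(\delta h)\Theta(h)|^2dh,\qquad\lambda_k=\sqrt k\,M_k\,dh.$$
By Proposition 12 and Corollary 10, for every interval $I\subset I_0$,
$$\limsup_{Q\to\infty}\langle\mu_Q(I)-\lambda_k(I)\rangle\ll_{I_0}k^{-1/16}.$$
Since $\lambda_k(I_0)$ is tight for each fixed $k$, so is $\mu_Q(I_0)$. Then (23) gives
$$\lim_{k\to\infty}\limsup_{Q\to\infty}\langle d(\mu_Q,\lambda_k)\rangle=0.$$
This remains true after both measures are multiplied by $|\Theta(0)/\Theta(h)|^2$, whose bounded-Lipschitz norm is $O_P(1)$ by (15).

Let $Q\to\infty$ and then $k\to\infty$. We conclude that $\sqrt{J_*}\,\kappa^{-1}|\Theta(0)\mathcal L(\delta h)|^2dh$ converges in law. The limit is $\lambda$ in the macroscopic setting and $e^{2\mathcal G_0}\tilde\lambda$ in the mesoscopic setting. Finally $J_*\sim\log(\delta\log Q)$, and in the mesoscopic setting $\kappa\sim e^{-\gamma}\delta\log Q$. ∎

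**Proof of Corollary 4.** For (a), apply (1) with an exponent in $(r,1)$. This gives uniform integrability, and Theorem 2 then gives the asymptotic.

For (b), put
$$Y(t)=\frac1{\log T}\int_{-1/2}^{1/2}|\zeta(\tfrac12+it+ih)|^2dh.$$
By Theorem 1 there is a constant $H_0$ such that, for all large $T$ and all odd integers $H\in[H_0,\log T]$,
$$\sum_{|j|<H/2}Y(\tau+j)\ge\frac H2\operatorname{erf}\Big(\frac{\log H}{2\sqrt n}\Big)$$
with probability at least $\frac12$. The convexity bound for $\zeta$ gives $\mathbb EY(\tau+j)^r=\mathbb EY(\tau)^r+O(T^{-1/3})$. Since $x\mapsto x^r$ is subadditive,
$$\mathbb EY(\tau)^r\gg H^{r-1}\operatorname{erf}\Big(\frac{\log H}{2\sqrt n}\Big)^r.$$
Choose an odd $H\ge H_0$ with $\log H\asymp\min\{(1-r)^{-1},\sqrt n\}$. Then $H^{r-1}\gg1$, and the error function is $\gg(1+(1-r)\sqrt n)^{-1}$. This matches (1). ∎
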